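\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{TheoremA}{Theorem}
\renewcommand{\theTheoremA}{\Alph{TheoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\lda}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HP}{\mathbb{H}P}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\Ho}{H}
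\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{On flexibly fillable contact manifolds and the homotopy type of their fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the contact boundary of a flexible Weinstein domain does not determine its homotopy type. For every $n\geq 9$ not divisible by $4$, there are simply-connected contact manifolds of dimension $2n-1$ with arbitrarily many flexible fillings, no two of which are homotopy equivalent. The same method disproves the homotopical form of a conjecture of Bowden--Crowley on symplectomorphisms of flexible domains, in every even dimension $\geq 12$. Among the counterexamples are fibered twists which are not detected by filtered symplectic homology.
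\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,\xi)$ be a closed contact manifold of dimension $2n-1\geq 5$. A \emph{Liouville filling} of it is a Liouville domain $(W,\lda)$ whose contact boundary is $(\Sigma,\xi)$. The filling is called \emph{topologically simple} if $c_1(TW)=0$ and $\pi_1(\Sigma)\to\pi_1(W)$ is injective. The model case is the standard contact sphere, all of whose Liouville fillings are diffeomorphic to the ball by the theorem of Eliashberg--Floer--McDuff \cite{McD91}. More generally, Barth--Geiges--Zehmisch \cite{BGZ19} proved that if $\Sigma$ is simply-connected and has a subcritical Weinstein filling, then all of its Liouville fillings are diffeomorphic. Some hypothesis of this kind is necessary, since there are contact manifolds with infinitely many homotopy types of Stein fillings \cite{Oba18}.

The natural class to consider next is that of \emph{flexible} Weinstein domains \cite{CE12}. They share two features with the ball. Their symplectic homology vanishes \cite{BEE12,MS18}, and when $c_1=0$ their boundaries are \emph{asymptotically dynamically convex} \cite{Laz20}, a weak form of dynamical convexity. These features allow one to recover much of the topology of a filling from its boundary. Lazarev \cite{Laz20} showed that all flexible fillings of such a contact manifold have the same integral cohomology groups, and Zhou \cite{Zh20} extended this to topologically simple Liouville fillings. The intersection form is determined as well, and so are the real cohomology ring and the diffeomorphism type in a number of cases \cite{ZhRing,ZhForm}. When the boundary is dynamically convex in the strict sense, Kwon--Oba \cite{KO} proved that a topologically simple filling with vanishing symplectic homology is a homology ball, and that a simply-connected flexible filling is the standard ball. See \cite{Sh26} for the homotopy groups of such fillings.

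These results point to the following question, which to our knowledge has been open even when all the fillings under consideration are flexible.

\begin{question*}
Does a flexibly fillable contact manifold determine the homotopy type of its fillings?
\end{question*}

Our first result says that it does not.

\begin{TheoremA}\label{thm:A}
Let $n\geq 9$ be an integer not divisible by $4$, and let $N\geq 2$. There is a closed simply-connected contact manifold of dimension $2n-1$ with topologically simple flexible Weinstein fillings $W_1,\dots,W_N$ such that the groups $\pi_{n-1}(W_j)$ are pairwise non-isomorphic.
\end{TheoremA}

Thus the theorem of Eliashberg--Floer--McDuff does not extend from subcritical to flexible fillings, even up to homotopy equivalence. In the smallest example, a contact $17$-manifold has two flexible fillings with
$$
\pi_8(W_1)\cong \Z_{24}\oplus\Z_2\oplus\Z_2,\qquad \pi_8(W_2)\cong\Z_{24}\oplus\Z_2 .
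$$
These two fillings are stably homotopy equivalent, so no homology theory distinguishes them. The main step of the proof is the construction of a contactomorphism of the boundary of a flexible domain which takes an $(n-1)$-sphere that is contractible in the domain to one that is not.

The second part of the paper concerns symplectomorphisms. Bowden--Crowley \cite{BC23} proved that a compactly supported symplectomorphism of a flexible domain with $c_1=0$ acts trivially on cohomology. They conjectured \cite[Conjecture 2.6]{BC23} that every compactly supported symplectomorphism of a flexible domain is isotopic, or at least homotopic, to the identity. We show that even the homotopical statement fails, whether or not the homotopy is required to fix the boundary.

\begin{TheoremA}\label{thm:B}\
\begin{enumerate}
\item For every $n\geq 6$ there is a simply-connected subcritical Weinstein domain of dimension $2n$ with $c_1=0$ which has a compactly supported exact symplectomorphism that is not homotopic to the identity relative to the boundary.
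\item For every $n\geq 8$ with $n\not\equiv 3 \pmod 4$ there is a simply-connected flexible Weinstein domain $W$ of dimension $2n$ with $c_1=0$ which has a compactly supported exact symplectomorphism acting nontrivially on $\pi_n(W)$.
\end{enumerate}
\end{TheoremA}

Kwon--Oba \cite[Section 5.2]{KO} proposed to test the conjecture on \emph{fibered twists}, which are defined whenever the Reeb flow on $\p W$ is periodic. By a theorem of Uljarevi\'c \cite{Ul17}, if the fibered twist is symplectically isotopic to the identity, then the filtered symplectic homology of $W$ is periodic. Kwon--Oba established this periodicity for dynamically convex Boothby--Wang boundaries, as evidence for the conjecture. The next theorem shows that the conjecture fails for fibered twists too, and that periodicity does not detect the failure. We write $\Gr(2,2m+1)$ for the Grassmannian of $2$-planes in $\C^{2m+1}$ with its Pl\"ucker embedding.

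\begin{TheoremA}\label{thm:C}
Let $m\geq 2$, and let $W$ be the complement of a standard tubular neighborhood of a smooth hyperplane section of $\Gr(2,2m+1)$. This is a topologically simple Liouville domain, Liouville homotopic to a subcritical one, whose boundary is Boothby--Wang of some period $T$. It satisfies
$$
\SH^{\epsilon+jT}(W;\Z_2)\cong \Ho(W,\p W;\Z_2)
$$
for small $\epsilon>0$ and every integer $j\geq 0$. Nevertheless, its fibered twist is not homotopic to the identity relative to the boundary.
\end{TheoremA}

As a consequence, the Boothby--Wang bundle over $\Gr(2,2m+1)$ is supported by an open book with subcritical pages, but it is not homotopy equivalent to any subcritically fillable manifold (Corollary \ref{cor:openbook}). Courte--Massot \cite{CM18} noted that the known examples of contact manifolds with flexible pages came from open books with trivial monodromy.

All three theorems have the same source. The dual variety of $\Gr(2,2m+1)$ has codimension three. Therefore the affine cone over this Grassmannian has a linear map to $\C^3$ without critical points away from the vertex. Its fibers form a bundle of Stein domains over $S^5$, and the monodromy is a family of compactly supported symplectomorphisms parametrized by $S^4$. We show that this family is homotopically nontrivial, using a cell of a complex Stiefel manifold which is attached by the Hopf map. We then absorb the parameters into a second factor, which can be chosen subcritical or flexible.

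The symplectic topology of projective manifolds with small dual variety was studied by Biran--Jerby \cite{BJ13}, to whom the subcriticality in Theorem \ref{thm:C} is due. The open books on Boothby--Wang bundles go back to Biran--Giroux, and the idea of detecting a fibered twist by the topology of its open book is used by Chiang--Ding--van Koert \cite{CDvK14}. The way we absorb parameters is a symplectic version of the Gromoll map \cite{Gr66}, combined with Thurston's scaling argument \cite{Th76}. Nontrivial families of compactly supported symplectomorphisms of a different origin were found in \cite{DRE15}.

\begin{remark*}
The contact manifolds in Theorem \ref{thm:A} are asymptotically dynamically convex, but they are not dynamically convex. We do not decide whether a dynamically convex contact manifold with a topologically simple filling of vanishing symplectic homology must be the standard sphere, a problem raised in \cite{KO}. Nor do we know whether the restrictions on $n$ in our theorems are necessary.
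\end{remark*}

\subsection*{Organization of the paper}
Section \ref{sec:families} introduces a homotopy invariant of families of symplectomorphisms and explains how to turn a family into a single map. Section \ref{sec:flex} collects what we need on flexible domains. The basic family is constructed in Section \ref{sec:Gr}. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in Sections \ref{sec:A}, \ref{sec:B} and \ref{sec:C}, respectively.

\section{Families of symplectomorphisms}\label{sec:families}

\subsection{Families of Liouville domains}
Let $(V,\lda)$ be a connected Liouville domain with completion $\widehat V$. We denote by $\Symp_c(\widehat V)$ the group of compactly supported diffeomorphisms $\psi$ such that $\psi^*\lda-\lda=dS$ for a compactly supported function $S$.

\begin{definition}
A \emph{$k$-family} on $V$ is a smooth family $\psi_t\in\Symp_c(\widehat V)$, $t\in S^k$, which is the identity at the base point of $S^k$, and such that all $\psi_t$ and the associated functions $S_t$ are supported in one compact subset of the interior of $V$.
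\end{definition}

A family with support in any compact subset of $\widehat V$ becomes a $k$-family after conjugation by the Liouville flow. A $0$-family is the same thing as a single symplectomorphism. We will use the following standard form of Moser's argument.

\begin{lemma}\label{lem:moser}
Let $D$ be a closed disk and $b_0\in D$. Let $(V_b,\lda_b)$, $b\in D$, be a smooth family of Liouville domains, and let $g_b:\p V_{b_0}\to\p V_b$ be a smooth family of contactomorphisms with $g_{b_0}=\id$. Then there is a smooth family of diffeomorphisms $F_b:\widehat V_{b_0}\to\widehat V_b$ with $F_{b_0}=\id$ and $F_b^*\lda_b-\lda_{b_0}=df_b$ such that, outside a fixed compact set, $f_b=0$ and $F_b$ is the symplectization of $g_b$.
\end{lemma}

\begin{proof}
The symplectizations of the $g_b$ trivialize the ends of the bundle $\bigcup_b\widehat V_b\to D$, and they preserve the Liouville forms. Extend this trivialization to a connection on the whole bundle. Parallel transport along the segments issuing from $b_0$ turns the $\lda_b$ into forms on $\widehat V_{b_0}$ which equal $\lda_{b_0}$ outside a compact set. Along each segment, the equation $\iota_{Y}d\lda_b=-\dot\lda_b$ defines a compactly supported time-dependent vector field $Y$. Composing its flow with the parallel transport gives $F_b$.
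\end{proof}

\subsection{Variation}\label{sec:var}
In this subsection $V$ is a compact simply-connected manifold with nonempty connected boundary, and $\psi_t:V\to V$, $t\in S^k$, is a continuous family of maps fixing $\p V$ pointwise.

\begin{definition}
Let $\delta:(D^d,S^{d-1})\to(V,\p V)$ be a continuous map, $d\geq 2$. The \emph{variation} $\var_\delta(\psi)\in\pi_{d+k}(V)$ is the class of the map
\begin{equation}\label{eq:var}
\p(D^d\times D^{k+1})\to V,\qquad (x,t)\mapsto
\begin{cases}\psi_t(\delta(x)) & t\in S^k,\\ \delta(x) & x\in S^{d-1}.\end{cases}
\end{equation}
For a single map $\Phi$, we write $\var_\delta(\Phi)$ for the variation of the family $\{\id,\Phi\}$ over $S^0$.
\end{definition}

The variation is unchanged under homotopies of $\psi$ through families of maps fixing $\p V$. It vanishes for the constant family $\id$, because \eqref{eq:var} then extends over $D^d\times D^{k+1}$. The domain of \eqref{eq:var} is the join $S^{d-1}*S^k$. Hence for any map $f:S^{l}\to S^k$ we have
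\begin{equation}\label{eq:compose}
\var_\delta(\psi\circ f)=\pm\var_\delta(\psi)\circ E^df,
\end{equation}
where $E^d$ denotes the $d$-fold suspension. Signs will play no role.

Suppose now that the $\psi_t$ are homeomorphisms. Put $N=V\times D^{k+1}$. Let $\overline\psi$ be the homeomorphism of $\p N$ given by $(v,t)\mapsto(\psi_t(v),t)$ on $V\times S^k$ and by the identity on $\p V\times D^{k+1}$. The \emph{twisted double}
$$
T_\psi=N\cup_{\overline\psi}N
$$
is obtained by attaching a second copy of $N$ to $N$ along $\overline\psi$. For $k=0$ it is the open book with page $V$ and monodromy $\psi$. We regard $V$ as the subspace $V\times\{0\}$ of the first copy.

\begin{lemma}\label{lem:double}
Suppose that $\Ho_j(V,\p V;\Z)=0$ for $j<d$ and that $\delta$ generates $\Ho_d(V,\p V;\Z)$. Then the inclusion $V\to T_\psi$ is $(d+k)$-connected, and the kernel of $\pi_{d+k}(V)\to\pi_{d+k}(T_\psi)$ is generated by $\var_\delta(\psi)$.
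\end{lemma}

\begin{proof}
The space $T_\psi$ is simply-connected by van Kampen's theorem. By excision,
$$
\Ho_j(T_\psi,N)\cong\Ho_j(N,\p N)\cong\Ho_{j-k-1}(V,\p V).
$$
The relative Hurewicz theorem shows that $(T_\psi,N)$ is $(d+k)$-connected, and that $\pi_{d+k+1}(T_\psi,N)$ is generated by the disk $\delta\times\id_{D^{k+1}}$ in the second copy of $N$. The boundary of this disk, viewed in the first copy and projected to $V$, is the map \eqref{eq:var}. The claim follows from the exact homotopy sequence of the pair.
\end{proof}

\subsection{Absorbing the parameters}
Let $\psi$ be a $k$-family on a Liouville domain $(V,\lda_V)$. For a smooth map $c:B\to S^k$, define a diffeomorphism of $V\times B$ by
$$
\Phi_c(v,z)=(\psi_{c(z)}(v),z).
$$

\begin{proposition}\label{prop:absorb}
The following hold for all sufficiently large $K>0$.
\begin{enumerate}
\item If $(B,\lda_B)$ is a Liouville domain and $c$ maps a neighborhood of $\p B$ to the base point, then $\Phi_c$ is isotopic to an exact symplectomorphism of $(V\times B,\lda_V+K\lda_B)$.
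\item If $B$ is a closed manifold with contact form $\lda_B$, then $\Phi_c$ is isotopic to a contactomorphism of $(V\times B,\ker(\lda_V+K\lda_B))$.
\end{enumerate}
In both cases the isotopy has compact support in the interior of $V\times B$.
\end{proposition}

\begin{proof}
Put $\theta_0=\lda_V+K\lda_B$ and $S(v,z)=S_{c(z)}(v)$. Then
$$
\Phi_c^*\theta_0=\theta_0+dS+\beta,
$$
where the $1$-form $\beta$ restricts to zero on every slice $V\times\{z\}$. Both $S$ and $\beta$ are independent of $K$ and have compact support in the interior. Set $\theta_u=\theta_0+u(dS+\beta)$ for $u\in[0,1]$, and let $\dim V=2d$.

In case (1), let $\dim B=2r$. The form $(d\theta_u)^{d+r}$ is a polynomial in $K$ of degree $r$. Its leading coefficient is a positive multiple of
$$
(d\lda_B)^r\wedge(d\lda_V+u\,d\beta)^d=(d\lda_B)^r\wedge(d\lda_V)^d,
$$
where the equality holds because $d\beta$ vanishes on the slices. By compactness, all $d\theta_u$ are symplectic when $K$ is large. Moser's argument gives an isotopy $\chi_u$ such that $\chi_u^*\theta_u-\theta_0$ is the differential of a function, where both the isotopy and the function are compactly supported in the interior. Then $\Phi_c\circ\chi_1$ is the required map.

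In case (2), let $\dim B=2r-1$. In the same way, $\theta_u\wedge(d\theta_u)^{d+r-1}$ is a polynomial in $K$ of degree $r$ whose leading coefficient is a positive multiple of $\lda_B\wedge(d\lda_B)^{r-1}\wedge(d\lda_V)^d$. So all $\theta_u$ are contact forms when $K$ is large. Gray stability gives an isotopy $\chi_u$ with $\ker\chi_u^*\theta_u=\ker\theta_0$, which is stationary outside the support of $dS+\beta$. Again we take $\Phi_c\circ\chi_1$.
\end{proof}

\section{Flexible Weinstein domains}\label{sec:flex}

We recall the definitions from \cite{Mu12} and \cite[Sections 7.7 and 11.8]{CE12}. Let $n\geq3$ and equip $\R^{2n-1}$ with the contact form $dz-\sum p_i\,dq_i$. Write $q'=(q_2,\dots,q_{n-1})$ and $p'=(p_2,\dots,p_{n-1})$. A \emph{loose chart} is a box
$$
R=\{|q_1|,|p_1|\leq1,\ |z|\leq a\}\times\{|q'|\leq b,\ |p'|\leq c\},\qquad a<bc,
$$
together with the Legendrian $\Lambda_0\subset R$ which is the product of a standard zigzag arc in the first factor with $\{p'=0\}$. A connected Legendrian $\Lambda$ is \emph{loose} if there is a contact embedding of such a box under which the preimage of $\Lambda$ is $\Lambda_0$. Looseness is preserved by contactomorphisms.

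A Weinstein domain of dimension $2n$ is \emph{subcritical} if all critical points have index less than $n$. It is \emph{flexible} if it decomposes into elementary cobordisms in each of which the attaching spheres of the $n$-handles form a loose link. In particular, attaching a subcritical handle, or a handle along a loose Legendrian sphere, preserves flexibility.

\begin{lemma}\label{lem:loose}
Let $X$ be a Weinstein domain of dimension $2n\geq6$. Every map $f:S^{n-1}\to\p X$ which is null-homotopic in $X$ is homotopic in $\p X$ to a loose Legendrian embedding.
\end{lemma}

\begin{proof}
The complex bundle $f^*\xi\oplus\C\cong f^*TX$ is trivial. A stably trivial complex bundle of rank $n-1$ over $S^{n-1}$ is trivial, so $f^*\xi\cong TS^{n-1}\otimes\C$. By Gromov's $h$-principle, $f$ is homotopic to a Legendrian immersion, and a generic Legendrian immersion is an embedding. Stabilizing it makes it loose without changing its homotopy class. See \cite[Chapter 7]{CE12} for these facts.
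\end{proof}

\begin{example}\label{ex:Z}
Let $2\leq p\leq l$ with $p+l$ even and at least $6$. The manifold $S^p\times D^l$ is parallelizable and has a Morse function with two critical points, of indices $0$ and $p$. By the existence theorem \cite[Theorem 13.1]{CE12}, it carries a flexible Weinstein structure with this Morse function and with $c_1=0$. We denote this domain by $Z_{p,l}$. It is subcritical if $p<l$. If $p=l$, its critical handle is attached along a loose Legendrian sphere. All of this remains true when the Liouville form is multiplied by a positive constant.
\end{example}

If $V$ and $Z$ are Weinstein domains, then $\widehat V\times\widehat Z$ is a Weinstein manifold with respect to the sum of the Liouville forms and the sum of the Morse functions. We regard $V\times Z$ as a Weinstein domain by identifying it with a large sublevel set. The Liouville flow makes this identification a homeomorphism on the boundaries, which restricts to a contact embedding of $(\operatorname{int}V\times\p Z,\ker(\lda_V+\lda_Z))$. Clearly $V\times Z$ is subcritical if $Z$ is. The following analogue is probably known to experts, and we include a proof.

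\begin{proposition}\label{prop:product}
Let $V$ be any Weinstein domain of dimension $2d>0$, and let $Z=Z_{r,r}$ with $r\geq3$. Then $V\times Z$ is flexible.
\end{proposition}

\begin{proof}
Normalize the Morse function $\phi_Z$ so that its minimum is $0$ and its critical point $z_1$ of index $r$ has value $2$. Let $\Lambda$ be the attaching sphere of $z_1$ in $Y=\phi_Z^{-1}(1)$, and put $\alpha=\lda_Z|_Y$. After perturbing and rescaling $\phi_V$, we may assume that its critical values are distinct and lie in $[0,1)$. Then $\phi=\phi_V+\phi_Z$ has distinct critical values, so it suffices to show that each critical handle has a loose attaching sphere.

The critical points of index $d+r$ are the pairs $(v,z_1)$ with $v$ of index $d$. Fix one, and choose a regular value $e$ of $\phi$ between $\phi(v,z_1)$ and the preceding critical value. Note that $e>2$. Let $L\subset V$ be the stable manifold of $v$. It is Lagrangian and $\lda_V|_L=0$. Choose a small Darboux box $U_0$ centered at $v$, with coordinates $(x,y)\in\R^d\times\R^d$, such that $L\cap U_0=\{y=0\}$ and such that $\phi_V$ is larger on $U_0$ than all critical values below $\phi_V(v)$. Then $\lda_V=-y\,dx+dh$ on $U_0$, with $h=0$ on $\{y=0\}$.

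Let $U\subset\widehat V$ be the image of $U_0$ under the Liouville flow for a large time $t$. After replacing $y$ and $h$ by $e^ty$ and $e^th$, the same formulas hold on $U$. The range of $x$ is unchanged, while the range of $y$ can be made as large as we wish.

The hypersurface $U\times Y$ is transverse to the Liouville vector field and meets each trajectory at most once. Along a trajectory through it, $\phi$ tends in backward time to a value less than $1$. In forward time $\phi$ tends to infinity or to a value at least $\phi(v,z_1)$. Hence the Liouville flow defines a contact embedding
$$
(U\times Y,\ker(\lda_V+\alpha))\to\phi^{-1}(e).
$$
The stable manifold of $(v,z_1)$ is the product of the stable manifolds of $v$ and $z_1$. So the preimage of its attaching sphere is $\{y=0\}\times\Lambda$.

Let $\rho_s$ be the Reeb flow of $\alpha$. The map $(u,w)\mapsto(u,\rho_{-h(u)}(w))$ pulls $\lda_V+\alpha$ back to $\alpha-y\,dx$ and fixes $\{y=0\}\times Y$ pointwise. Let $R\subset Y$ be a loose chart for $\Lambda$, and write $\alpha=e^f(dz-p\,dq)$ on $R$. With $y=e^fy'$, the contact form on $U\times R$ becomes
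$$
e^f(dz-p\,dq-y'\,dx),
$$
and the Legendrian becomes $\{y'=0\}\times\Lambda_0$. For large $t$ and after a rescaling $(x,y')\mapsto(\kappa x,\kappa^{-1}y')$, this region contains $\{|x|\leq b,\ |y'|\leq c\}\times R$. It therefore contains a loose chart for the attaching sphere.
\end{proof}

\section{Linear sections of Grassmannians}\label{sec:Gr}

Fix $m\geq2$ and put $d=4m-4$. Let $h:S^{4m-1}\to\HP^{m-1}$ be the quaternionic Hopf map, and let $\eta$ denote any suspension of the Hopf map $S^3\to S^2$. The purpose of this section is to prove the following.

\begin{theorem}\label{thm:family}
There are a Weinstein domain $V$ of dimension $2d$, a homotopy equivalence $V\simeq\HP^{m-1}$, and a map $\delta:(D^d,S^{d-1})\to(V,\p V)$ with the following property. For each $k\in\{4,5,6\}$ there is a $k$-family $\psi$ on $V$ such that
$$
\var_\delta(\psi)=h\circ\eta^{k-3}\neq0\quad\text{in }\pi_{d+k}(V).
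$$
\end{theorem}

\subsection{The cone and its link}\label{sec:cone}
Let
$$
\mathcal C=\{u\wedge v\neq0\;|\;u,v\in\C^{2m+1}\}\subset\Lambda^2\C^{2m+1}
$$
be the affine cone over $\Gr(2,2m+1)$ with its vertex removed. It is a complex manifold of dimension $4m-1$. Let $P\subset\mathcal C$ be the set of its unit vectors. The space of linearly independent pairs $(u,v)$ is a principal $\SL_2(\C)$-bundle $\widetilde{\mathcal C}\to\mathcal C$. Its total space is homotopy equivalent to the Stiefel manifold $\operatorname{U}(2m+1)/\operatorname{U}(2m-1)$.

Regard $\C^{2m+1}$ as the irreducible representation of $\mathfrak{sl}_2(\C)$, and let $\langle\cdot,\cdot\rangle$ be its invariant nondegenerate symmetric bilinear form. Each $\zeta\in\mathfrak{sl}_2(\C)$ defines a skew form $s_\zeta(u,v)=\langle\zeta u,v\rangle$, and hence a linear function on $\Lambda^2\C^{2m+1}$. A nonzero $\zeta$ is conjugate to a multiple of the standard semisimple element or to the standard nilpotent element. In both cases it has a one-dimensional kernel on $\C^{2m+1}$, so $s_\zeta$ has rank $2m$. A basis of $\mathfrak{sl}_2(\C)$ gives a map
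$$
s=(s_1,s_2,s_3):\mathcal C\to\C^3.
$$

\begin{lemma}\label{lem:submersion}
The map $s$ is a submersion.
\end{lemma}

\begin{proof}
The tangent space of $\mathcal C$ at $u\wedge v$ is spanned by the bivectors $u\wedge w$ and $w\wedge v$. If $s_\zeta$ vanishes on all of them, then the independent vectors $u$ and $v$ both lie in the kernel of $s_\zeta$. This forces $\zeta=0$.
\end{proof}

For $\varepsilon>0$, consider the affine variety $A=s_1^{-1}(\varepsilon)\subset\mathcal C$. The next lemma is the topological heart of the paper.

\begin{lemma}\label{lem:kernel}
There is a homotopy equivalence $A\simeq\HP^{m-1}$ under which the kernel of $\pi_{4m}(A)\to\pi_{4m}(\mathcal C)$ is the group of order two generated by $h\circ\eta$.
\end{lemma}

\begin{proof}
Let $\widetilde A\subset\widetilde{\mathcal C}$ be the preimage of $A$. Split $\C^{2m+1}=\C^{2m}\oplus\ker s_1$. The function $s_1(u,v)$ is a nondegenerate $\SL_2(\C)$-invariant quadratic form on $\C^{2m}\otimes\C^2$, and $\widetilde A$ is the product of an affine quadric in this space with $\C^2$. The compact group $\SU(2)$ preserves a real subspace of dimension $4m$ on which the quadratic form is positive definite. Hence $\widetilde A$ deformation retracts to an $\SU(2)$-invariant round sphere $S^{4m-1}$, on which the action is that of the unit quaternions on $\mathbb H^m$. Comparing the homotopy sequences of the two principal bundles, we see that the induced map $\HP^{m-1}\to A$ is a homotopy equivalence.

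The fiber of $h$ is contractible in $S^{4m-1}$, because $m\geq2$. So
\begin{equation}\label{eq:hinj}
h_*:\pi_j(S^{4m-1})\to\pi_j(\HP^{m-1})\quad\text{is injective for every }j.
\end{equation}
Suppose that $\gamma\in\pi_{4m}(A)$ vanishes in $\pi_{4m}(\mathcal C)$. By naturality, its image under the connecting homomorphism to $\pi_{4m-1}(\SL_2(\C))$ is zero. Thus $\gamma$ comes from $\pi_{4m}(\widetilde A)=\{0,\eta\}$.

It remains to show that $h\circ\eta$ does vanish in $\mathcal C$, for which it suffices to prove that $\pi_{4m}(\widetilde{\mathcal C})=0$. The Stiefel manifold has three cells of positive dimension, namely of dimensions $4m-1$, $4m+1$ and $8m$. The first two form the suspension of $\C P^{2m}/\C P^{2m-2}$; see \cite{Ja76}. If $x$ generates $\Ho^2(\C P^{2m};\Z_2)$, then
$$
\operatorname{Sq}^2x^{2m-1}=(2m-1)\,x^{2m}\neq0 .
$$
Hence the $(4m+1)$-cell is attached to $S^{4m-1}$ by $\eta$, and $\pi_{4m}(\widetilde{\mathcal C})=0$.
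\end{proof}

\subsection{A bundle of Stein domains}
Along $s^{-1}(0)$, the radial vector field of $\mathcal C$ lies in the kernel of $ds$. By Lemma \ref{lem:submersion}, $s|_P$ is therefore a submersion along $P\cap s^{-1}(0)$. Since $P$ is compact, we can fix $\varepsilon>0$ so that $s|_P$ is a submersion over the closed ball $\mathcal B\subset\C^3$ of radius $\varepsilon$. Put
$$
M_b=P\cap s^{-1}(b)\quad(b\in\mathcal B),\qquad V_b=\{y\in s^{-1}(b)\;|\;|y|\leq1\}\quad(b\in\p\mathcal B).
$$
The function $|y|^2$ is strictly plurisubharmonic on $\mathcal C$. It makes the $M_b$ into a smooth family of closed contact manifolds over $\mathcal B$. It also makes the $V_b$ into a smooth family of Liouville domains of dimension $2d$ over $\p\mathcal B\cong S^5$, with $\p V_b=M_b$. The $V_b$ are compact because the vertex of the cone lies over $0$.

Let $b_0=(\varepsilon,0,0)$ and $V=V_{b_0}$. A small perturbation of $|y|^2$ in the interior turns $V$ into a Weinstein domain. By Lemma \ref{lem:moser}, the perturbation changes the completion only by a compactly supported exact symplectomorphism, and we suppress it from the notation.

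Write $\mathcal E=\bigcup_{b\in\p\mathcal B}V_b$. The radial projection $y\mapsto y/|y|$ is a diffeomorphism from $s^{-1}(\p\mathcal B)$ to $P\setminus M_0$, and it takes $\mathcal E$ to $P\cap\{|s|\geq\varepsilon\}$. Hence
\begin{equation}\label{eq:decomp}
P\cong\mathcal E\cup\bigcup_{b\in\mathcal B}M_b .
\end{equation}
Applying Gray stability along the segments issuing from $b_0$, we obtain a smooth family of contactomorphisms $g_b:M_{b_0}\to M_b$, $b\in\mathcal B$, with $g_{b_0}=\id$.

\begin{lemma}\label{lem:VA}
The inclusion $V\to A$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
The space $s^{-1}(\p\mathcal B)$ is the union of $\mathcal E$ and the part where $|y|\geq1$. Radial projection and the maps $g_b$ identify the latter part with $\p V\times(\mathcal B\setminus\{0\})$, in such a way that $s$ becomes $(w,b)\mapsto\varepsilon b/|b|$. So $s$ is a fiber bundle over $\p\mathcal B$, whose fiber over $b_0$ is $V$ with an open collar attached. By homogeneity, $s$ is a fiber bundle over $\C^3\setminus\{0\}$. Now $A$ is the preimage of the contractible subset $\{\varepsilon\}\times\C^2$, and the lemma follows.
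\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Divide $\p\mathcal B$ into two hemispheres $D_\pm$ whose common boundary $S^4$ contains $b_0$. Lemma \ref{lem:moser}, applied over each hemisphere with the same contactomorphisms $g_b$, gives exact symplectomorphisms $F^\pm_b:\widehat V\to\widehat V_b$ for $b\in D_\pm$. For $t\in S^4$, the maps $F_t^+$ and $F_t^-$ agree outside a compact set. Therefore
$$
\psi_t=(F^-_t)^{-1}\circ F^+_t\in\Symp_c(\widehat V),\qquad \psi_{b_0}=\id .
$$
After enlarging $V$ and the $V_b$ inside their completions, we may regard $\psi$ as a $4$-family on $V$.

By construction, $\mathcal E$ is obtained by gluing two copies of $V\times D^5$ along $V\times S^4$ by means of $\psi$. The induced trivialization of $\p\mathcal E$ is given by the $g_b$, so it extends to a trivialization $\p V\times\mathcal B$ of the second piece in \eqref{eq:decomp}. Think of $\mathcal B$ as $D^5\times[-1,1]$ with the intervals over $\p D^5$ collapsed, so that its two faces are $D_\pm$. Then the second piece is just a collar joining the two copies of $\p V\times D^5$. It follows that $P$ is homotopy equivalent to the twisted double $T_\psi$. Under this equivalence and the radial retraction $\mathcal C\simeq P$, the inclusion $V\to T_\psi$ corresponds to the inclusion $V\to\mathcal C$.

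Lemmas \ref{lem:kernel} and \ref{lem:VA} give $V\simeq\HP^{m-1}$. By Lefschetz duality, $\Ho_j(V,\p V)\cong\Ho^{2d-j}(\HP^{m-1})$ vanishes for $j<d$ and is $\Z$ for $j=d$. The boundary $\p V$ is simply-connected, since $V$ is a simply-connected Weinstein domain of dimension at least $6$. By the Hurewicz theorem, a generator of $\Ho_d(V,\p V)$ is represented by a disk $\delta$. Since $d+4=4m$, Lemma \ref{lem:double} shows that $\var_\delta(\psi)$ generates the kernel of $\pi_{4m}(V)\to\pi_{4m}(\mathcal C)$. By Lemma \ref{lem:kernel}, we conclude that $\var_\delta(\psi)=h\circ\eta$.

For $k=5,6$, precompose $\psi$ with a smooth based map $S^k\to S^4$ representing $\eta^{k-4}$. By \eqref{eq:compose}, the resulting $k$-family has variation $h\circ\eta^{k-3}$. The classes $\eta$, $\eta^2$, $\eta^3$ are nonzero in the stable homotopy groups of spheres \cite{To62}. So the variations are nonzero by \eqref{eq:hinj}.
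\end{proof}

\section{Homotopy type of flexible fillings}\label{sec:A}

In this section we prove Theorem \ref{thm:A}. We first construct the contactomorphism mentioned in the introduction.

\begin{proposition}\label{prop:contacto}
Let $n\geq9$ be not divisible by $4$. There are a $3$-connected flexible Weinstein domain $X$ of dimension $2n$, a contactomorphism $\Psi$ of $\p X$, and a loose Legendrian sphere $\Lambda\subset\p X$ such that $\Lambda$ is null-homotopic in $X$ and $\Psi(\Lambda)$ is not.
\end{proposition}

\begin{proof}
We can write $n=(4m-4)+(k+1)$ with $m\geq2$ and $k\in\{4,5,6\}$. Take $V$, $\delta$ and the $k$-family $\psi$ from Theorem \ref{thm:family}. Let
$$
Z=Z_{k+1,k+1}=S^{k+1}\times D^{k+1},
$$
and let $c:\p Z=S^{k+1}\times S^k\to S^k$ be the second projection. Multiply the Liouville form of $Z$ by a large constant. By Proposition \ref{prop:absorb}(2), the map $\Phi_c$ is isotopic to a contactomorphism $\Psi$ of $V\times\p Z$, through maps with compact support in the interior.

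Put $X=V\times Z$. This domain has dimension $2n$ and is homotopy equivalent to $\HP^{m-1}\times S^{k+1}$. It is flexible by Proposition \ref{prop:product}. Extending by the identity over $\p V\times Z$, we regard $\Phi_c$ and $\Psi$ as homotopic self-maps of $\p X$. Then $\Psi$ is a contactomorphism of $\p X$.

Fix $z_0\in S^{k+1}$ and consider the sphere
$$
f:\p(D^d\times D^{k+1})\to\p X,\qquad f(x,t)=(\delta(x),(z_0,t)).
$$
It has dimension $d+k=n-1$. It is null-homotopic in $X$, since the same formula extends it over $D^d\times D^{k+1}$. On the other hand, $\pr_V\circ\Phi_c\circ f$ is exactly the map \eqref{eq:var}. Hence
$$
(\pr_V)_*[\Psi\circ f]=\var_\delta(\psi)\neq0\quad\text{in }\pi_{n-1}(V),
$$
and $\Psi\circ f$ is not null-homotopic in $X$. By Lemma \ref{lem:loose}, we can take for $\Lambda$ a loose Legendrian sphere homotopic to $f$ in $\p X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
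Let $X$, $\Psi$ and $\Lambda$ be as in Proposition \ref{prop:contacto}, and let $\nu\in\pi_{n-1}(X)$ be the nonzero class of $\Psi(\Lambda)$. Let $W$ be obtained from $X$ by attaching a Weinstein $n$-handle along the parametrized sphere $\Lambda$. Let $W'$ be obtained by attaching the same handle along $\Psi(\Lambda)$, using the composition of the attaching map with $\Psi$.

Both attaching spheres are loose, so $W$ and $W'$ are flexible. Their boundaries are obtained from $\p X$ by Legendrian surgeries which correspond to each other under $\Psi$. Hence $\p W$ and $\p W'$ are contactomorphic. On the other hand,
\begin{equation}\label{eq:cells}
W\simeq X\vee S^n,\qquad W'\simeq X\cup_\nu D^n .
\end{equation}

For $j=1,\dots,N$, let $W_j$ be the boundary connected sum of $j-1$ copies of $W'$ and $N-j$ copies of $W$. Each $W_j$ is flexible, and its boundary is the contact connected sum $\Sigma$ of $N-1$ copies of $\p W$. Each $W_j$ is $3$-connected. It follows that $c_1(TW_j)=0$ and that $\Sigma$ is simply-connected, so $W_j$ is topologically simple.

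Let $G$ be the $(n-1)$-st homotopy group of the wedge of $N-1$ copies of $X$. It is a finitely generated abelian group by Serre's theorem. Let $\nu_i\in G$ be the class $\nu$ in the $i$-th copy. By \eqref{eq:cells},
$$
\pi_{n-1}(W_j)\cong G/\langle\nu_1,\dots,\nu_{j-1}\rangle .
$$
Projecting to the $i$-th wedge summand shows that $\nu_i\notin\langle\nu_1,\dots,\nu_{i-1}\rangle$. So for $i<j$ the group $\pi_{n-1}(W_j)$ is a proper quotient of $\pi_{n-1}(W_i)$. A finitely generated abelian group is never isomorphic to a proper quotient of itself, and this completes the proof.
\end{proof}

\begin{example}
For $n=9$ we have $m=2$ and $k=4$. Then $X\simeq S^4\times S^5$, and $\nu$ is the composition $h\circ\eta:S^8\to S^7\to S^4$. Since $\pi_8(S^4)\cong\Z_2\oplus\Z_2$ and $\pi_8(S^5)\cong\Z_{24}$, we obtain the groups stated in the introduction. The stable $4$-stem is zero \cite{To62}, so $\nu$ is stably trivial, and $W$ and $W'$ are stably homotopy equivalent.
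\end{example}

\begin{remark}
The first part of the argument also applies to subcritical domains. Replace $Z$ by $D^6$, $Z_{3,5}$, $Z_{4,6}$ or $Z_{5,7}$, with $k=5,4,5,6$ respectively, and let $c$ be the projection of $\p Z$ to $S^k$. For every $n\geq7$ this gives a simply-connected subcritical domain $X$ of dimension $2n$, and a contactomorphism of $\p X$ which does not extend to a continuous map $X\to X$. Thus the diffeomorphism between two fillings provided by \cite{BGZ19} cannot in general be chosen to respect given identifications of the contact boundaries.
\end{remark}

\section{Symplectomorphisms of flexible domains}\label{sec:B}

In this section we prove Theorem \ref{thm:B}. Let $V$, $\delta$ and $\psi$ be as in Theorem \ref{thm:family}, for some $m\geq2$ and $k\in\{4,5,6\}$. Let $Z$ be either the standard ball $D^k$ with $k$ even, or one of the domains $Z_{p,k}=S^p\times D^k$ of Example \ref{ex:Z}. Let $\gamma:D^k\to Z$ be the identity in the first case, and the inclusion of $\{z_0\}\times D^k$ in the second. We multiply the Liouville form of $Z$ by a large constant and put
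$$
X=V\times Z,\qquad \Delta=\delta\times\gamma:(D^{d+k},S^{d+k-1})\to(X,\p X).
$$

\begin{lemma}\label{lem:symplecto}
There is an exact symplectomorphism $\Psi$ of $X$, compactly supported in the interior, such that $\var_\Delta(\Psi)\neq0$ in $\pi_{d+k}(X)$.
\end{lemma}

\begin{proof}
Let $c:Z\to S^k$ be the projection to $D^k$, followed by a smooth map $D^k\to S^k$ of degree one which sends a neighborhood of $\p D^k$ to the base point. By Proposition \ref{prop:absorb}(1), $\Phi_c$ is isotopic relative to the boundary to an exact symplectomorphism $\Psi$. So $\var_\Delta(\Psi)=\var_\Delta(\Phi_c)$.

The latter class is represented by a map on $\p(D^d\times D^k\times[-1,1])$. Identify $D^k\times[-1,1]$ with $D^{k+1}$. Let $c':\p D^{k+1}\to S^k$ be equal to $c\circ\gamma$ on the face $D^k\times\{1\}$ and to the base point elsewhere. It has degree $\pm1$. Directly from \eqref{eq:var}, we get
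$$
(\pr_V)_*\var_\Delta(\Phi_c)=\pm\var_\delta(\psi\circ c')=\pm\var_\delta(\psi),
$$
which is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For the first assertion, take $Z$ to be one of the subcritical domains
$$
D^4,\qquad Z_{2,4},\qquad Z_{3,5},\qquad Z_{4,6},
$$
with $k=4,4,5,6$ respectively. They have dimensions $4,6,8,10$. Since $\dim V=8m-8$ with $m\geq2$ arbitrary, $X=V\times Z$ can have any even dimension $2n\geq12$. The domain $X$ is subcritical and simply-connected. It has $c_1=0$, because $\Ho^2(V;\Z)=0$ and $c_1(TZ)=0$. The symplectomorphism $\Psi$ of Lemma \ref{lem:symplecto} has nonzero variation, so it is not homotopic to the identity relative to $\p X$.

For the second assertion, write $n=(4m-4)+k$ with $m\geq2$ and $k\in\{4,5,6\}$, and take $Z=Z_{k,k}$. Then $X$ has dimension $2n$ and is flexible by Proposition \ref{prop:product}, and $\Delta$ is an $n$-disk. By Lemma \ref{lem:loose}, we can deform $\Delta$ through maps of pairs so that its boundary is a loose Legendrian sphere $\Lambda$. This does not change the variation.

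Attach a Weinstein handle to $X$ along $\Lambda$. The resulting domain $W$ is flexible and $3$-connected. Extend $\Psi$ over the handle by the identity. The disk $\Delta$ and the core of the handle together form a sphere $\sigma\in\pi_n(W)$. The map $\Psi$ fixes the core and replaces $\Delta$ by $\Psi\circ\Delta$, so
$$
\Psi_*\sigma-\sigma=\pm\,\iota_*\var_\Delta(\Psi),
$$
where $\iota:X\to W$ is the inclusion. Since $\Lambda$ is null-homotopic in $X$, we have $W\simeq X\vee S^n$, and $\iota_*$ is injective. Therefore $\Psi_*\sigma\neq\sigma$.
\end{proof}

\section{Fibered twists and filtered symplectic homology}\label{sec:C}

\subsection{Proof of Theorem \ref{thm:C}}
Let $m\geq2$ and $n=4m-2$. The proof of Lemma \ref{lem:submersion} shows that a skew form on $\C^{2m+1}$ defines a smooth hyperplane section of $\Gr(2,2m+1)$ exactly when it has rank $2m$. All such forms are equivalent, so we may take the hyperplane section to be $H=\{s_1=0\}$. The complement $W$ of a standard tubular neighborhood of $H$ is a Liouville domain of dimension $2n$. Its boundary is the Boothby--Wang bundle over $H$, and it is Liouville homotopic to a Stein domain in $\Gr(2,2m+1)\setminus H$; see \cite[Section 6]{CDvK14} and \cite{BJ13}.

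The fibered twist $\tau$ is supported in a collar of $\p W$. There it moves points along the Reeb flow for a time which increases from $0$ to the period $T$ across the collar. We use the following two known results.
\begin{enumerate}
\item[(a)] If the dual variety of a projective manifold is not a hypersurface, then the complement of a smooth hyperplane section is subcritical \cite[Theorem 6.A]{BJ13}. This applies here, since the skew forms of rank less than $2m$ on $\C^{2m+1}$ have codimension three.
\item[(b)] The Boothby--Wang bundle over $\Gr(2,2m+1)$ is supported by an open book with page $W$ and monodromy $\tau$ \cite[Section 6]{CDvK14}. In the notation of Section \ref{sec:cone}, this bundle is $P$, and the fibration of the open book is $s_1/|s_1|$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The projection $\mathcal C\to\Gr(2,2m+1)$ identifies $A$ with the complement of $H$, and the radial projection identifies $A$ with the interior of a page of the open book in (b). By Lemma \ref{lem:kernel}, $W\simeq\HP^{m-1}$. In particular $W$ and $\p W$ are simply-connected and $c_1(TW)=0$. By (a), $W$ is Liouville homotopic to a subcritical domain, so $\SH(W)=0$.

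By Lefschetz duality, $\Ho_j(W,\p W;\Z)$ vanishes for $j<4m$ and is $\Z$ for $j=4m$. Represent a generator by a disk $\delta$. By (b), $P$ is the twisted double of $\tau$ or of $\tau^{-1}$, and these two spaces are homeomorphic by exchanging the halves. Lemma \ref{lem:double} with $k=0$, together with Lemma \ref{lem:kernel}, gives
\begin{equation}\label{eq:vartau}
\var_\delta(\tau)=h\circ\eta\neq0\quad\text{in }\pi_{4m}(W).
\end{equation}
Hence $\tau$ is not homotopic to the identity relative to $\p W$.

We now compute the filtered symplectic homology over $\Z_2$. By adjunction, $c_1(TH)$ is $2m$ times the hyperplane class. So the Morse--Bott family of Reeb orbits of period $pT$ has Robbin--Salamon index $4mp$. We use the Morse--Bott spectral sequence of \cite[Theorem 5.4]{KvK16}, with the conventions of \cite[Section 5.1]{KO}. It converges to $\SH(W)$, and its first page in total degree $\ell$ is
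$$
E^1_{p,\ell-p}=\begin{cases}\Ho_{\ell+n}(W,\p W)&p=0,\\ \Ho_{\ell-4mp+n-1}(\p W)&p\geq1.\end{cases}
$$
Its truncation to the columns $p\leq j$ converges to $\SH^{\epsilon+jT}(W)$.

Below, $i$ ranges over $0,\dots,m-1$. The group $\Ho_*(W,\p W)$ has one generator in each degree $4m+4i$. By the exact sequence of the pair, $\Ho_*(\p W)$ has one generator in each of the degrees $4i$ and $4m-1+4i$. Thus the column $p\geq0$ has even generators in the total degrees $4mp+2+4i$, and the column $p\geq1$ has in addition odd generators in the total degrees $4m(p-1)+3+4i$.

Altogether, each total degree $\ell\geq2$ with $\ell\equiv2,3\pmod4$ occurs exactly once, and no other degree occurs. Since $\SH(W)=0$, each odd generator must kill the even generator of one degree less, which lies in the preceding column. In the truncation to $p\leq j$, the survivors are therefore exactly the even generators of the column $j$. We conclude that
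$$
\SH_*^{\epsilon+jT}(W)\cong\Ho_{*+n-4mj}(W,\p W)
$$
for every $j\geq0$.
\end{proof}

\subsection{Open books with subcritical pages}
An open book with Weinstein page $Y$ and trivial monodromy is the boundary of the subcritical domain $Y\times D^2$. The open book in (b) cannot be replaced by one of this form, even up to homotopy equivalence.

\begin{corollary}\label{cor:openbook}
For $m\geq2$, the Boothby--Wang bundle $P$ over $\Gr(2,2m+1)$ is supported by an open book with subcritical pages, but it is not homotopy equivalent to the boundary of any subcritical Weinstein domain.
\end{corollary}

\begin{proof}
The first statement follows from (a) and (b). Suppose that $P\simeq\p X$ for a subcritical domain $X$. Then $\dim X=2n+2$, and $X$ has the homotopy type of a complex of dimension at most $n$. The inclusion $\p X\to X$ is $(n+1)$-connected, and $W\to P$ is $(n+2)$-connected by Lemma \ref{lem:double}. Hence the composition $W\to P\to X$ is a map of simply-connected spaces which induces isomorphisms on homology in degrees at most $n$. Neither $W$ nor $X$ has homology in higher degrees, so the composition is a homotopy equivalence. But the nonzero class \eqref{eq:vartau} vanishes in $\pi_{4m}(P)$, which is a contradiction.
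\end{proof}

\end{document}
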